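# Transversality and torsion suffice: robust mixing and stable ergodicity near a KAM circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guardia and Paradela proved that two analytic twist maps generate a robustly transitive system near an invariant circle of constant type, provided the second map splits the circle by a sufficiently small amount. We remove the small parameter. If a smooth area-preserving map has a Diophantine invariant circle with twist, and a second such map carries the circle across itself, then near the circle the pair is $C^1$-robustly mixing and stably ergodic. The main step is an arithmetic proposition showing that resonances cannot obstruct the construction of hyperbolic orbits.

## 1. Introduction

### 1.1 Known results

The blenders that Guardia and Paradela [GP] construct in the three-body problem rest on their Theorem A. It concerns two real-analytic exact maps. The first has an invariant circle with twist $\tau$ and rotation number of constant type, with Diophantine constant $\alpha$. The second is $O(\varepsilon)$-close to an integrable map and splits the circle transversally by an angle of order $\varepsilon$. If
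$$\varepsilon\le\varepsilon_0\min\{\tau,\alpha\},$$
then the pair is $C^1$-robustly transitive on an annulus around the circle. Their Theorem B treats skew products and cylinders of a fixed length, with $\varepsilon_0$ depending on that length. These results combine Cresson's transversality–torsion mechanism [C] with blenders [BD, NP].

The strongest later results I know are the following.

- Paradela [P1] extends the mechanism to higher dimensions. He obtains mixing on entire laminations for small $\varepsilon$ in typical unfoldings.
- Paradela [P2] proves ergodicity, with two-dimensional centre, for *almost every small* $\varepsilon$. He points out that his local mechanism gives neither every $\varepsilon$ nor stable ergodicity.
- Li and Turaev [LT] obtain symplectic blenders near a whiskered circle with a homoclinic orbit *after a perturbation*. Their construction without perturbation uses a cubic tangency.

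On closed surfaces, generic pairs are transitive [KN], and pairs that expand on average mix exponentially [DD].

### 1.2 New results

Let $S$ be a Riemannian surface with an area form. A *conservative map* is a $C^\infty$ embedding of an open subset of $S$ into $S$ that preserves the form. A *word* in $f:U_0\to S$ and $g:U_1\to S$ is a finite composition of these maps, without inverses, on its natural domain.

Let $\gamma$ be a smooth invariant circle of a conservative map $f$, on which $f$ is smoothly conjugate to a rotation by a Diophantine number $\beta$ of any exponent. Put $\mathbb T=\mathbb R/\mathbb Z$. For every $K$, the classical Birkhoff normal form gives smooth area-preserving coordinates with $\gamma=\mathbb T\times\{0\}$ and
$$f(\varphi,J)=(\varphi+\beta+\tau J+\dots+\tau_{K-1}J^{K-1},\,J)+O(J^K).\tag{1}$$
We call $\gamma$ a *KAM circle* if $\tau\ne0$.

We say that $g$ *crosses* $\gamma$ if $g$ maps some compact arc of $\gamma\cap U_1$ into a tubular neighbourhood of $\gamma$, with endpoints on opposite sides of $\gamma$. The crossing need not be transverse.

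**Theorem 1.** *Let $f,g$ be conservative, let $\gamma$ be a KAM circle of $f$, and suppose that $g$ crosses $\gamma$. Then $\gamma$ has an open neighbourhood $V$ with the following properties.*

*(a) Robust mixing. Take any pair of $C^1$ embeddings sufficiently $C^1$-close to $(f,g)$, and any nonempty open sets $B,B'\subset V$. For every large $t$ there is a word $w$ of length $t$ in that pair with $w(B)\cap B'\neq\emptyset$.*

*(b) Stable ergodicity. Take any conservative pair $(\tilde f,\tilde g)$ sufficiently $C^\infty$-close to $(f,g)$, with $\tilde f$ exact (zero flux through $\gamma$). For any $B,B'\subset V$ of positive area there is a word $w$ in that pair such that $w(B)\cap B'$ has positive area.*

The hypotheses of [GP, Theorem A] imply ours. We need no smallness, analyticity, constant type, genericity or exclusion of parameters. For exact maps the criterion is necessary and sufficient.

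**Corollary 2.** *Let $f,g$ be exact conservative diffeomorphisms of $\mathbb T\times\mathbb R$, isotopic to the identity, and let $\gamma$ be an essential KAM circle of $f$. The conclusions of Theorem 1 hold if and only if $g(\gamma)\ne\gamma$.*

*Proof.* If $g(\gamma)=\gamma$, each side of $\gamma$ is invariant. Otherwise, zero flux forces $g(\gamma)$ to have points on both sides, so $g$ crosses $\gamma$. ∎

For example, consider the standard maps
$$f_k(\varphi,J)=(\varphi+J+k\sin2\pi\varphi,\ J+k\sin2\pi\varphi).$$
The corollary applies to $(f_k,f_{k'})$ near every KAM graph of $f_k$, for *every* $k'\ne k$. Indeed, $f_k^{-1}f_{k'}$ is a vertical shear, which preserves no graph.

Theorem 1 also applies to the two scattering maps of the planar three-body problem. For $m_0\neq m_1$ and all large angular momenta, [GP, §5.3] provides a KAM circle of one map that the other crosses. These maps are therefore stably ergodic on an annulus.

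We next treat skew products. Assume $\|Df^{\pm1}\|$ and $\|Dg^{\pm1}\|$ have suprema less than $\Lambda$. Fix $0<\vartheta<1/\Lambda$ and compact sets $K_i\subset U_i$. Let $\Sigma=\{0,1\}^{\mathbb Z}$, with left shift $\sigma$. A *$\delta$-skew product* is a map $\mathcal F(\omega,z)=(\sigma\omega,F_\omega z)$ such that:

- $F_\omega:U_{\omega_0}\to S$ is an embedding, $\delta$-close in $C^1$ to $f$ if $\omega_0=0$ and to $g$ if $\omega_0=1$;
- $d_{C^0}(F_\omega,F_{\omega'})\le\delta\vartheta^n$ whenever $\omega_i=\omega'_i$ for $|i|\le n$.

An orbit segment is *confined* if each $F_\omega$ is applied at a point of $K_{\omega_0}$. A *box of depth $T\geq0$* is the product of an open subset of $S$ with a cylinder prescribing $\omega_i$ for $-T\le i<T$.

**Theorem 3.** *Under the hypotheses of Theorem 1 there are a neighbourhood $V$ of $\gamma$ and $\delta>0$ such that every $\delta$-skew product has the following property. Let $\mathcal U,\mathcal U'$ be boxes of arbitrary depths $T,T'$. Suppose that a confined segment of length $T$ leads from $\mathcal U$ to $\Sigma\times V$, and one of length $T'$ leads from $\Sigma\times V$ to $\mathcal U'$. Then $\mathcal F^t(\mathcal U)\cap\mathcal U'\ne\emptyset$ for all large $t$.*

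No constant depends on the depths. After shrinking the domains so that $\Lambda$ is finite, Theorem 1(a) is the case $T=T'=0$ with $F_\omega$ depending only on $\omega_0$.

**Scope.** These results concern Theorems A and B of [GP] and the local mechanisms of [P1, P2] on surfaces. They give no estimate for the width of $V$ (see §6). They do not replace the global conclusions of [P1, P2] or the higher-dimensional constructions of [GP, LT].

**Method.** We want every point near $\gamma$ to have an infinite, uniformly hyperbolic itinerary. In [GP], the small parameter keeps low-order resonances out of the relevant strip. Without it, a point might be forced through resonances of decreasing order until it has no continuation. Section 2 excludes this.

## 2. The arithmetic proposition

Let $\beta$ be irrational. Let $E(x,y,z)$ be smooth near $\mathbf b=(\beta,\beta,\beta)$, with
$$E_{xz}\equiv0,\qquad E_x(t,t,t)=E_z(t,t,t)\ne0.\tag{2}$$
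The second condition will come from preservation of area.

For a large integer $M$ put
$$\rho=M^{-1/2},\qquad \eta=M^{-100},\qquad N=2M^{100},\qquad I_s=[\beta-s\rho,\beta+s\rho].$$
Implied constants do not depend on $M$. We write $\operatorname{den}r$ for the reduced denominator of $r\in\mathbb Q$, and use the maximum norm on $\mathbb R^2$.

A *state* is a pair $(x,y)$, and its *height* is $y$. Given $(x,y)\in I_4^2$ and an integer $n\in[M,N]$, there is at most one $z\in I_4$ with
$$E(x,y,z)\in ny+\mathbb Z.$$
When it exists, set $\Phi_n(x,y)=(y,z)$. Let $D_n$ be the domain of $\Phi_n$.

An *$M$-tree* is a rooted tree whose nodes carry states in $I_2^2$, subject to the following rule. A node $Z$ has one child for each $n$ such that $\Phi_n(Z)$ is defined and has height in $I_1$. The state of that child is within $\eta$ of $\Phi_n(Z)$.

A state is *free* if its height is more than $\eta$ away from every rational with denominator at most $M$.

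**Proposition 4.** *There are arbitrarily large $M$ for which every $M$-tree with a free root is infinite.*

For the rest of this section assume the contrary: for every large $M$ there is a finite $M$-tree with a free root.

### 2.1 Two elementary tools

**(S) Sieve.** Let $1\le D\le M^{O(1)}$. Forbid at most one residue class modulo each prime dividing $D$. Then consecutive allowed integers differ by at most $M^{o(1)}$.

Indeed, suppose $D$ has $k$ prime factors. By inclusion–exclusion, any $\ell$ consecutive integers contain at least $\ell2^{-k}-2^k$ allowed ones. The divisor bound gives $4^k=M^{o(1)}$.

**(I) Interpolation.** Fix $C\ge1$ and $k\le100$. Let $F$ be bounded in $C^{300}$, uniformly in $M$. If $F=O(M^{-k})$ on an $o(\rho)$-dense subset of $I_{1/C}$, then $F=O(M^{-k})$ and $F'=O(M^{1-k})$ on $I_C$.

To see this, replace $F$ by its Taylor polynomial of degree $299$ at $\beta$. The error is $O(M^{-149})$ in $C^1(I_C)$. Then rescale by $\rho$ and use Lagrange interpolation at $300$ well-separated points.

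### 2.2 Traps

By passing to the subtree of a deepest free node, we may assume that only the root is free.

Replace each non-root height by the rational with denominator at most $M$ lying within $\eta$ of it. For the root height $y$, Dirichlet's theorem gives a reduced fraction $p/m$ with $m\le M^{100}$ and $|y-p/m|\le\eta/m$. Freeness gives $m>M$. Replace $y$ by $p/m$. Finally, replace the first coordinate of each child by the new height of its parent. Each coordinate moves by at most $2\eta$.

Suppose a height $y$ has been replaced by $p/m$. As $n$ runs through $[M,M+m)\subset[M,N]$, the numbers $np/m$ cover $m^{-1}\mathbb Z$ modulo $1$, and $|ny-np/m|\le2M^{-99}$. Recall that $E_z\ne0$.

We thus obtain, for a constant $C$ and every large $M$, a *trap*. This is a finite rooted tree with states $(x,y)\in I_C^2$, $y\in\mathbb Q$, such that:

- **(T1)** $\operatorname{den}y\ge M/C$ at the root, and $\operatorname{den}y\le CM$ at every other node.
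- **(T2)** If $z\in I_{1/C}$ and $E(x,y,z)\in\mathbb Z+\mathbb Zy$, then the node $(x,y)$ has a child $(y,\bar z)$ with $|\bar z-z|\le CM^{-99}$.

Traps behave well under unimodular changes of variable. Let $\chi(t)=(a't+b')/(ct-a)$ have integer coefficients and determinant $\pm1$. Define
$$\tilde E(\chi x,\chi y,\chi z)=\frac{E(x,y,z)}{cy-a}.$$
Then $\tilde E$ satisfies (2), with the irrational number $\chi\beta$ in place of $\beta$. Moreover,
$$\mathbb Z+\mathbb Z\chi y=\frac{\mathbb Z+\mathbb Zy}{cy-a},\qquad \operatorname{den}\chi y=|cy-a|\operatorname{den}y.$$
So a fixed $\chi$ takes traps for $E$ to traps for $\tilde E$, with a different constant $C$.

### 2.3 The children lie on a Möbius curve

The next lemma uses the determinant method of Bombieri and Pila [BP]. The special role of Möbius maps is familiar from Huxley's work [H].

**Lemma 5.** *Fix $c_0>0$ and let $M$ be large. Let $(x,y)$ be a node of a trap with $m=\operatorname{den}y\ge c_0M$. Let $z_j\in I_{1/C}$ be the solutions of $E(x,y,z_j)=j/m$, $j\in\mathbb Z$, and let $r_j$ be the heights of the corresponding children. Then $m\asymp M$ and*
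$$r_j=\frac{aj+b}{cj+d},$$
*where $a,b,c,d$ are integers, $(a,c)$ is nonzero and bounded, and*
$$(a-c\beta)E_{zz}(\mathbf b)=2cE_z(\mathbf b).\tag{3}$$
*On a set of indices with gaps at most $M^{o(1)}$, we have $\operatorname{den}r_j=|cj+d|\asymp M$.*

*Proof.* Write $z_j=\Psi(j/m)$, where $\Psi$ is the inverse of $E(x,y,\cdot)$. The derivatives of $\Psi$ are bounded and $|\Psi'|\asymp1$. The indices $j$ form an interval of length $\asymp\rho m$.

If $m>M^3$, consecutive $r_j$ differ by $O(M^{-3})$. By (T1) they then all coincide, which is impossible. Hence $m\le M^3$ and $r_j=\Psi(j/m)+O(m^{-33})$. The forward differences therefore satisfy
$$\Delta^kr_j=m^{-k}\big(\Psi^{(k)}(j/m)+O(1/m)\big),\qquad 1\le k\le4.$$
In particular the $r_j$ are distinct.

Take five consecutive terms, and regard $r=(r_{j+i})_{0\le i\le4}$ as a function of $i$. Newton's formula gives $r=\sum_{k=0}^4e_ki^k$ with $e_k=O(m^{-k})$. Modulo the span of $1,i,i^2$,
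$$r\equiv e_3i^3+O(m^{-4}),\qquad ir\equiv e_2i^3+O(m^{-3}).$$
Thus $\det(1,i,i^2,r,ir)=O(m^{-6})$. This determinant is rational with denominator $O(M^5)$, so it vanishes.

Since $\beta\ne0$, the same argument applies to $1/r$. Multiplying the rows by $r$ gives $\det(r,ir,i^2r,1,i)=0$.

Suppose $1,i,r,ir$ were linearly independent. Their span would contain $i^2$ and $i^2r$, so it would be invariant under multiplication by $i$. It would then contain the five independent vectors $1,i,\dots,i^4$, which is absurd.

Hence there is a nontrivial relation $(ci+d)r=ai+b$. If $ad-bc=0$, four of the values of $r$ would coincide. So any five consecutive $r_j$ are values of one Möbius function of $j$. Such a function is determined by three values, so a single one works for all $j$.

Write this function as $(aj+b)/(cj+d)$, with integers satisfying $\gcd(a,b,c,d)=1$. By Cramer's rule they have size $M^{O(1)}$. A prime dividing both $aj+b$ and $q_j:=cj+d$ divides $ad-bc$, and it does so for at most one residue class of $j$. By (S), $|q_j|=\operatorname{den}r_j\le CM$ on a set of indices with gaps at most $M^{o(1)}$.

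Taking first and second differences of $q_jr_j=aj+b$ gives
$$q_j\Delta r_j=a-cr_{j+1},\qquad q_j\Delta^2r_j=-2c\,\Delta r_{j+1}.$$
Hence $1\le|a|+|c|=O(|q_j|/m)$. At the indices just found, this gives $m\asymp|q_j|\asymp M$ and $a,c=O(1)$.

Eliminating $q_j$ gives $(a-c\beta)\Psi''+2c(\Psi')^2=O(\rho)$. Since $\Psi'=1/E_z$ and $\Psi''=-E_{zz}/E_z^3$, this is (3) up to $O(\rho)$. Only finitely many pairs $(a,c)$ occur, so (3) holds exactly for large $M$. ∎

Applying the lemma to a root shows that (3) has a coprime solution $(a,c)$. Choose $\chi$ as in §2.2 with denominator $ct-a$. Then (3) says $E_{zz}/E_z=\chi''/\chi'$ at the base point, so $\tilde E_{zz}$ vanishes there.

We may therefore assume $E_{zz}(\mathbf b)=0$. From now on, (3) forces **$c=0$** in Lemma 5.

### 2.4 The function $E$ is affine with rational coefficients

**Lemma 6.** *There are rationals $A_0\neq0$, $B_1$, $\theta$, independent of $M$, such that*
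$$E(x,y,z)=A_0(x+z)+B_1y+\theta+O(M^{-97})\quad\text{on }I_C^3.$$

*Proof.* Write $\approx$ for equality up to $O(M^{-98})$.

At a node as in Lemma 5 we now have $r_j=(aj+b)/d$, with $0<d\asymp M$. Call those $r_j$ that have denominator exactly $d$, and the corresponding children, *good*. The good heights are $M^{-1+o(1)}$-dense in $I_{1/C}$.

We apply Lemma 5 only to the root, its good children, and their good children. All constants are therefore uniform. Let $Q$ be a fixed common multiple of the possible values of $a$.

Define
$$A(y)=E_z(x,y,\beta),\qquad B(x,y)=E(x,y,\beta)-\beta A(y).$$
By (2), $A$ does not depend on $x$. At each of our nodes,
$$E(x,y,z_j)=\frac jm=\frac{dz_j-b}{am}+O(M^{-99}).$$
By (I), it follows that
$$A(y)\approx\frac d{am},\qquad B(x,y)\approx-\frac b{am},\qquad E(x,y,z)\approx A(y)z+B(x,y)\quad(z\in I_C).\tag{4}$$

We use the following form of Jarník's lattice-triangle argument.

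**(L)** *Let $Y\subset d^{-1}\mathbb Z$ be the set of good heights below one of our nodes. Let $F$ be bounded in $C^{300}$. Suppose $F(y)\approx k_y/(qd)$ on $Y$, with $k_y\in\mathbb Z$ and a single positive integer $q\le M^{o(1)}$. Then $F(y)\approx F_1y+F_0$ on $I_C$, where*
$$\operatorname{den}F_1\le M^{o(1)},\qquad F_0\in(qd\operatorname{den}F_1)^{-1}\mathbb Z,\qquad F_1=F'(\beta)+O(M^{-97}).$$

Indeed, three consecutive lattice points $(dy,k_y)$ span a triangle of area at most $M^{-1+o(1)}$. All these points are therefore collinear. Two consecutive points give the claims on the denominators, and (I) gives the rest.

Let $X\subset d_0^{-1}\mathbb Z$ be the set of good heights below the root. For $x\in X$, let $Y_x\subset d_x^{-1}\mathbb Z$ be the set of good heights below the corresponding child.

By (4) at the nodes $(x,y)$ with $y\in Y_x$, both $A(y)$ and $B(x,y)$ are approximated by elements of $(Qd_x)^{-1}\mathbb Z$. So (L) gives
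$$A(y)\approx A_1y+A_0,\qquad B(x,y)\approx B_1(x)y+B_0(x)\qquad(x\in X,\ y\in I_C).$$
The rationals $B_1(x)$ have denominators at most $M^{o(1)}$ and lie within $O(\rho)$ of $B_y(\beta,\beta)$. Hence they all equal one rational $B_1$. Consequently $B_0(x)\in(qd_x)^{-1}\mathbb Z$, where $q=Q\operatorname{den}B_1$.

Put $H(x)=B(x,\beta)-B_1\beta$. This function is smooth, and $H\approx B_0$ on $X$. Use (4), and then (I) first in $y$ and then in $x$, to obtain
$$E(x,y,z)\approx(A_1y+A_0)z+B_1y+H(x)\quad\text{on }I_C^3.$$
By (I), the first derivatives of the two sides agree up to $O(M^{-97})$. The second condition in (2) now gives
$$H'(t)=A_1t+A_0+O(M^{-97}).\tag{5}$$

By (4) at the good children of the root, $A(x)\approx d_x/(a_xd_0)$ with $a_x\mid Q$. Therefore $A(x)H(x)$ is approximated on $X$ by elements of $(Qqd_0)^{-1}\mathbb Z$. By (L), $AH$ is affine on $I_C$ up to $O(M^{-98})$.

On the other hand, (5) shows that $AH$ is, up to $O(M^{-97})$, a polynomial of degree at most three with cubic coefficient $A_1^2/2$. Hence $A_1^2=O(M^{-97}\rho^{-3})$. Since $\operatorname{den}A_1\le M^{o(1)}$, we get $A_1=0$.

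This proves the formula, with $\theta=B_0(x)-A_0x$ for any one $x\in X$. The three coefficients have denominators at most $M^4$. Those obtained for $M$ and $M+1$ differ by $O(M^{-96})$, so they coincide. The coefficients are thus eventually constant, and $A_0=E_z(\mathbf b)\ne0$. ∎

### 2.5 A height that never decreases

For the affine function of Lemma 6, the equation $E=j/m$ reads
$$z=\lambda j/m+\mu y-x+\nu,\qquad m=\operatorname{den}y,\tag{6}$$
with fixed rationals $\lambda\ne0$, $\mu$, $\nu$. The coefficient of $x$ is $-1$, and this is what will prevent the denominators from decaying.

Fix a prime $p$. Write $|\cdot|$ for the $p$-adic absolute value, and put $\langle t\rangle=\max(1,|t|)$. Then $|\lambda/m|=|\lambda|\langle y\rangle$. For $t,s\in\mathbb Q_p$ with $s\ne0$, we have:

- $|t+js|=\max(|t|,|s|)$ for all integers $j$ outside at most one class modulo $p$;
- $|t+js|\ge|s|/p$ for all integers $j$ outside at most one class modulo $p^2$.

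We define local heights $\mathcal H_p$ on $\mathbb Q^2$ so that, for allowed $j$,
$$\mathcal H_p(y,z)\ge\max\{\mathcal H_p(x,y),\,c_p\langle y\rangle\},\qquad \langle z\rangle\ge c_p\mathcal H_p(y,z).\tag{7}$$
The constants $c_p\in(0,1]$ depend only on $p,\lambda,\mu,\nu$.

*Type 1: $|\lambda|\ge1$.* Put $\mathcal H_p(x,y)=\langle y\rangle$ and $c_p=1$. If $p\nmid m$, then (7) is automatic. If $p\mid m$, it holds outside one class modulo $p$.

*Type 2: $|\lambda|<1$ and $|\mu|\le1$.* Put $\mathcal H_p(x,y)=\max\{\langle x\rangle,\langle y\rangle,|\nu|\}$. Solving (6) for $x$ gives $|x|\le\mathcal H_p(y,z)$. So the first inequality in (7) holds for every $j$.

*Type 3: $|\lambda|<1<|\mu|$.* The contraction $\kappa\mapsto(1+\kappa^2)/\mu$ of $\mathbb Z_p$ has a fixed point $\kappa$. It satisfies $0<|\kappa|<1$ and $\kappa+\kappa^{-1}=\mu$. Put
$$\ell(x,y)=y-\kappa x+\frac{\kappa\nu}{1-\kappa},\qquad \mathcal H_p=|\ell|.$$
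Then $\ell(y,z)=\kappa^{-1}\ell(x,y)+\lambda j/m$. So the first inequality in (7) holds outside one class modulo $p$.

For types 2 and 3, we also forbid one class modulo $p^2$, to ensure $|z|\ge|\lambda|\langle y\rangle/p$. Since $\mathcal H_p(y,z)=O(\max\{\langle y\rangle,\langle z\rangle\})$, the second inequality in (7) follows.

There are finitely many primes of types 2 and 3. Let $\Pi$ be their product. As $p+1<p^2$, some class modulo $\Pi^2$ satisfies all their conditions. Apply (S) within that class. When $m=O(M)$, the integers $j$ allowed at every prime have gaps at most $M^{o(1)}$.

Put $\mathcal H=\prod_p\mathcal H_p$ and $c_*=\prod_pc_p>0$. For allowed $j$, (7) gives
$$\mathcal H(y,z)\ge\max\{\mathcal H(x,y),\,c_*\operatorname{den}y\},\qquad \operatorname{den}z\ge c_*\mathcal H(y,z).\tag{8}$$

*End of the proof of Proposition 4.* Let $(x,y)$ be a non-root node with $\operatorname{den}y\ge c_*^2d_0$, where $d_0\asymp M$ is as in §2.4. Both coordinates have denominator $O(M)$, by (T1) and Lemma 5.

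The value (6) lies in $I_{1/(2C)}$ for $\asymp M^{1/2}$ consecutive integers $j$. Choose an allowed one. By Lemma 6 and (T2), the node has a child $(y,\bar z)$ with $\bar z=z+O(M^{-97})$. Since $\operatorname{den}z=O(M^2)$ and $\operatorname{den}\bar z=O(M)$, we have $\bar z=z$.

Start at a good child of the root and repeat this step. By (8), $\mathcal H\ge c_*d_0$ at every subsequent node. Every subsequent height therefore has denominator at least $c_*^2d_0$, and the process never stops. This contradicts the finiteness of the trap. ∎

## 3. From the maps to the arithmetic model

Take $K=2000$ in (1). Since $\tau\neq0$, the frequency $y=\beta+\tau J+\cdots$ can replace $J$ as a coordinate. The area form becomes $v(y)\,d\varphi\wedge dy$ with $v\neq0$.

Let $L(\varphi,y)=(\varphi+y,y)$. On $\mathbb T\times I_6$ we have $\|f-L\|_{C^1}=O(M^{-999})$. Since $\|DL^n\|\le n+1$, iterating $n\le N$ times multiplies this error by $O(N^3)$. Hence
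$$\|f^n-L^n\|_{C^1}=O(M^{-500})\quad\text{on }\mathbb T\times I_5,\qquad 0\le n\le N.\tag{9}$$

We first turn a topological crossing into a transverse one, in the spirit of [BW].

**Lemma 7.** *There are a word $h$ and a point $p\in\gamma$ such that $h(\gamma)$ meets $\gamma$ transversally at $h(p)$.*

*Proof.* Choose an arc $\Gamma\subset g(\gamma)$ crossing a thin strip around $\gamma$. At a boundary point of $\Gamma\cap\gamma$ in $\Gamma$, the germs of $g(\gamma)$ and $\gamma$ differ. So $g^{-1}(\gamma)$ contains an arc $\Gamma'$ in the strip joining $\gamma$ to a point off $\gamma$. Suppose that point has $y>\beta$; the other case is symmetric.

For large $M$, both arcs attain every height in $[\beta,\beta+\rho]$. Parametrize them by $[0,1]$. For each arc, the heights attained at points where $|\dot y|\le\rho/3$ form a set of length at most $\rho/3$. So some height is attained by both arcs with $|\dot y|>\rho/3$.

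The second derivatives are bounded. Near these two points, therefore, $g(\gamma)$ and $g^{-1}(\gamma)$ are graphs $\varphi=u_1(y)$ and $\varphi=u_2(y)$ over a common interval of length $\asymp\rho^2=1/M$, with $u_i'=O(1/\rho)$.

Take $n=M^2$. The function $u_1(y)+ny-u_2(y)$ has derivative at least $n/2$ and varies by $\asymp M$. By (9), the image of the first graph under $f^n$ meets the second transversally. Put $h=gf^ng$. ∎

Fix this word $h$. By transversality, the heights $x,y$ of a point and of its image parametrize the graph of $h$ near $p$:
$$h(\xi(x,y),x)=(\zeta(x,y),y)=:P(x,y).$$
Here $\xi,\zeta$ are smooth real-valued lifts, and $\partial_2\xi\ne0$. Preservation of area gives $-v(x)\,\partial_2\xi=v(y)\,\partial_1\zeta$. Thus $P$ is a chart, and
$$E(x,y,z)=\xi(y,z)-\zeta(x,y)$$
satisfies (2). For this $E$ we have $\Phi_n=P^{-1}hL^nP$ on $D_n$.

Now fix a large $M$ given by Proposition 4. The number $\delta$ is chosen last.

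*Block $n$* is the word $hf^n$, for $M\le n\le N$. Let $G$ be the corresponding composition of fibre maps of a $\delta$-skew product, written in the chart $P$. By (9), for small $\delta$,
$$\|G-\Phi_n\|_{C^1}\le\eta/2\quad\text{on }D_n.\tag{10}$$
We record three facts.

**Entry.** The free states in the interior of $I_1^2$ form an open set $R$. It contains states of the form $(\beta,y)$, so $h^{-1}P(R)$ meets $\gamma$. Since $f|_\gamma$ is minimal, there are a neighbourhood $V$ of $\gamma$, a compact set $R'\subset R$ and an integer $N_0$ with this property: every point of $V$ is sent into $P(R')$ by some $hf^n$ with $n\le N_0$.

**Growth.** A *$u$-arc* is a $C^1$ graph $x=\psi(y)$ with $|\psi'|\le1$. Its *size* is the length of its interval of heights. For $\Phi_n$ we have
$$dz=\frac{(n-E_y)\,dy-E_x\,dx}{E_z}.$$
So $G$ maps $u$-arcs in $D_n$ to $u$-arcs, and expands heights by a factor $\gtrsim M$.

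Suppose that $Z\in D_n$ and that $Z,G(Z)\in I_{3/2}^2$. A $u$-arc of size $s\le\rho/2$ starting at $Z$ can leave $D_n$ only when the height of its $\Phi_n$-image reaches $\partial I_4$. Hence $G$ maps an initial subarc onto a $u$-arc of size $\min(2s,\rho/2)$ starting at $G(Z)$.

**Winding.** A continuous path in $I_4\times I_3$ is *long* if its height varies by at least $\rho/4$. It is *full* if its heights cover $I_1$.

Along a long path, $ny+\zeta(x,y)$ varies by $\gtrsim M^{1/2}$. Modulo $1$, it therefore sweeps across the interval $\xi(y,I_2)$. So for every $n\in[M,N]$, some subpath lies in $D_n$ and its $\Phi_n$-image has exactly $I_2$ as its set of heights. Any path within $\eta$ of that image is full, and in particular long.

## 4. Proof of Theorem 3 and Theorem 1(a)

Write $F^t_\omega=F_{\sigma^{t-1}\omega}\circ\dots\circ F_\omega$. All orbits below use the maps on fixed compact subsets of their domains. If $\omega_i=\omega_i'$ for all $i<t$, then for $0\le j\le t$,
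$$d(F^j_\omega z,F^j_{\omega'}z)\le\sum_{i=0}^{j-1}\delta\vartheta^{t-1-i}\Lambda^{j-1-i}\le\frac{\delta}{1-\vartheta\Lambda}.\tag{11}$$
By induction, this also shows that the second orbit is defined whenever the first is one of these orbits.

Let $(\omega,z)\in\mathcal U$ be the start of the given confined segment, and let $B$ be the open factor of $\mathcal U$. Freeze the symbols $\omega_i$ for $i<T$. For a finite string $u$, let $\omega^u$ consist of the frozen symbols, then $u$, then zeros. Where it is defined, put
$$Z_u=P^{-1}\circ F_{\omega^u}^{T+|u|}.$$

By Entry and (11), there is a string $u_0$ with $Z_{u_0}(z)\in R$. If $u'$ is $u$ followed by block $n$, then (10) and (11) give, for small $\delta$,
$$|Z_{u'}(z')-\Phi_nZ_u(z')|\le\eta\quad\text{when }Z_u(z')\in D_n.\tag{12}$$
Appending blocks to $u_0$ therefore produces an $M$-tree of states $Z_u(z)$ with a free root. By Proposition 4 and König's lemma, it has an infinite branch.

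Let $\omega^*$ be the sequence defined by this branch. By (11), the true states of $z$ along $\omega^*$ lie within $O(\delta)$ of the nodes. So Growth applies at every block.

At the end of $u_0$, the image of $B$ contains a short vertical segment starting at the state of $z$. After finitely many blocks, part of this segment becomes a $u$-arc of size $\rho/2$. By (11), there are then a finite string $u$ and an arc $\alpha\subset B$ such that $Z_u(\alpha)$ is long.

By Winding and (12), we may append any nonempty list of blocks and, after shrinking $\alpha$, obtain a full path. The block lengths include two consecutive integers, so every large total length occurs. By (11), changing the later symbols moves this full path by only $O(\delta)$.

Apply the same construction backwards from $\mathcal U'$, using $f^{-1}$, $h^{-1}$ and the angle $-\varphi$. Estimate (11) holds for the inverse maps with another constant. The construction has its own integer $M'$. Shrink $V$ and $\delta$ so that they work in both directions.

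Put $n_*=\max(M,M')$ and $\rho_*=n_*^{-1/2}$. Join the forward and backward strings by $n_*$ zeros. The forward path has angular diameter less than $1$ and contains a subpath crossing the strip $|y-\beta|\le\rho_*/2$. By (9), the $n_*$ inserted maps carry this subpath to a path in $|y-\beta|\le0.6\rho_*$ that winds more than three times around the annulus.

The backward path has angular diameter less than $1$ and crosses the strip $|y-\beta|\le0.9\rho_*$. The two paths must therefore intersect. This gives an orbit from $\mathcal U$ to $\mathcal U'$ of any sufficiently large prescribed length. ∎

## 5. Proof of Theorem 1(b)

We use the Whitney-smooth KAM theorem of Lazutkin and Pöschel [L, Pö]. Applied to the normal form (1), it gives the following.

**(K)** *Given $\epsilon>0$, let $s>0$ be small enough, and let $\tilde f$ be exact, conservative and sufficiently $C^\infty$-close to $f$. Then there are $C^1$ coordinates $(\phi,\Omega)$ on $\{|y-\beta|<3s\}$ with*
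$$|\Omega-y|\le\epsilon s,\qquad\|d\Omega-dy\|\le\epsilon,$$
*and a closed set $\mathcal C\subset[\beta-s,\beta+s]\setminus\mathbb Q$ of positive length, such that $\tilde f(\phi,\Omega)=(\phi+\Omega,\Omega)$ whenever $\Omega\in\mathcal C$.*

Take $\epsilon$ small and $3s<\rho_*$. Put $\mathcal K=\{\Omega\in\mathcal C\}$. From now on $f$, $g$, $h$ and all words refer to the perturbed pair, while the chart $P$ is unchanged. KAM theory also enters the ergodicity proof of [P2]. Here we combine it with Proposition 4 and the classical argument of expanding a density point.

**Step 1: the conclusion holds for $B,B'\subset\mathcal K$.** Irrational rotations are ergodic. So, by Fubini's theorem, there are sets $\mathcal C_1,\mathcal C_2\subset\mathcal C$ of positive length such that, up to null sets,
$$\bigcup_{n\ge0}f^nB\supset\{\Omega\in\mathcal C_1\},\qquad \bigcup_{n\ge0}f^{-n}B'\supset\{\Omega\in\mathcal C_2\}.$$
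Consider the map $Z\mapsto(\Omega(h^{-1}PZ),\Omega(PZ))$ on $[\beta-2s,\beta+2s]^2$. After rescaling by $s$, it is $C^1$-close to the identity. The preimage of $\mathcal C_1\times\mathcal C_2$ therefore has positive area. Hence $f^{n'}hf^n(B)\cap B'$ has positive area for some $n,n'\geq0$.

**Step 2: almost every point of $V$ is sent into $\mathcal K$ by some word.** Let $\mathcal A$ be the Borel set of points with this property. Its complement is forward invariant. We work in the chart $P$.

Every $u$-arc of size $\rho/2$ in $I_2^2$ meets $\mathcal A$ in length at least some fixed $\ell_0>0$. Indeed, block $M$ maps a subarc onto a full path. On that path $\Omega$ takes every value in $\mathcal C$, and both $\Omega$ and the block map have bounded derivatives.

Suppose $V\setminus\mathcal A$ has positive area. By Entry, so does $R\setminus\mathcal A$. Choose $Z_0\in R$ that is a density point of the complement of $\mathcal A$ along the vertical line through $Z_0$.

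By (10) and Proposition 4, there is an infinite branch starting at $Z_0$. By Growth, for each $k$ there is a vertical segment $\alpha_k$ starting at $Z_0$ that the first $k$ blocks map onto a $u$-arc of size $\rho/2$ in $I_2^2$. The length of $\alpha_k$ is at most $2^{-k}$.

These compositions have bounded distortion on $\alpha_k$. To check this, write $G(\psi(y),y)=(X(y),Y(y))$ for a block map $G$. The image graph $\psi_1$ satisfies
$$\psi_1''\circ Y=\frac{X''Y'-X'Y''}{(Y')^3}.$$
Here $|X'|\le2$, $|Y'|\gtrsim M$ and $\partial_xG=O(1)$. Therefore
$$\sup|\psi_1''|\le\tfrac12\sup|\psi''|+C_M.$$
All the intermediate arcs thus have uniformly bounded curvature, and the functions $\log|Y'|$ are uniformly Lipschitz. The sizes of the intermediate arcs decrease geometrically backwards in time. Summing these sizes gives a distortion bound independent of $k$.

The proportion of $\mathcal A$ in $\alpha_k$ tends to zero. By bounded distortion and the forward invariance of the complement, so does its proportion in the image of $\alpha_k$. This contradicts the lower bound $\ell_0$.

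**Step 3.** Let $B,B'\subset V$ have positive area. By Step 2, some word sends a positive-area part of $B$ into $\mathcal K$. By Step 2 for the inverse maps, some word sends a positive-area part of $\mathcal K$ into $B'$. Step 1 connects these two subsets of $\mathcal K$. ∎

## 6. Remarks on the hypotheses

**Preservation of area by $g$ cannot be dropped.** Let $f=L$ and $0<\beta<1$. Let $g(\varphi,y)=(-2y,2\varphi)$ on a small disc about $(\beta/2,\beta)$. Then $g$ crosses $\gamma$ transversally.

The map $f$ preserves $2^{-k}\mathbb Z^2$, and $g$ sends this set into $2^{1-k}\mathbb Z^2$. The closed disc contains no integer point. Starting from a point of $2^{-k}\mathbb Z^2$, one can thus apply $g$ at most $k$ times, and the orbit is a finite set of periodic points of $f$.

An arbitrarily small perturbation of $f$ makes these periodic orbits attracting. All images of a small enough ball then stay near this finite set. Dyadic points are dense, so Theorem 1(a) fails for every $V$.

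**The twist cannot be dropped.** Take $f(\varphi,J)=(\varphi+\beta,J)$ and $g(\varphi,J)=(\varphi,J+\sin2\pi\varphi)$. If $\beta$ is replaced by a nearby rational $p/q$, then $\varphi$ modulo $1/q$ is invariant.

**The width of $V$.** Theorem A of [GP] states the width $\alpha/|\log\varepsilon|^3$. That width requires an assumption beyond their (A0)–(A2), so it cannot hold in our generality.

To see this, use angles modulo $2\pi$. Let $T_0$ be the conjugate of $(\varphi,J)\mapsto(\varphi+\beta+J,J)$ by the time-one map of the Hamiltonian $\kappa J^3\sin\varphi$, with $\kappa>0$ small and fixed. It has the first integral
$$\mathcal I=J+\kappa J^3\cos\varphi+O(J^5).$$
Let $T_1(\varphi,J)=(\varphi+\pi,J+\varepsilon\sin\varphi)$ on a small fixed neighbourhood of the origin. Then
$$\mathcal I\circ T_1-\mathcal I=-2\kappa J^3\cos\varphi+O(\varepsilon+|J|^5),$$
which is negative for $J\ge C\varepsilon^{1/3}$. Orbits starting near $J=0$ therefore never rise above $O(\varepsilon^{1/3})$. This example does not affect the applications in [GP], where $T_1$ is close to $T_0$.
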